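\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Higher eigenvalues of spheres]{The round sphere maximizes higher eigenvalues in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $l$ and all large $n$, the round metric on $S^n$ is the unique maximizer in its conformal class of the normalized Laplace eigenvalue at which the spherical harmonics of degree $l$ begin. We also prove the corresponding sharp bound for Schr\"odinger operators with signed potentials.
\end{abstract}
\maketitle

\section{Introduction}

Let $(S^n,g_0)$ be the unit sphere and let $g$ be a smooth metric conformal to $g_0$. We write $0=\lambda_0(g)<\lambda_1(g)\le\lambda_2(g)\le\dots$ for the eigenvalues of the problem
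\[
-\Delta_g u=\lambda u,
\]
repeated according to multiplicity. The conformal spectrum of the sphere consists of the numbers
\[
\Lambda_k(n)=\sup_g\ \lambda_k(g)\left(\frac{\Vol(g)}{\Vol(g_0)}\right)^{2/n}.
\]
They are finite by a theorem of Korevaar \cite{Kor}. Colbois and El Soufi \cite{CE} showed that $\Lambda_k(n)\ge nk^{2/n}$, which is the value for $k$ disjoint equal spheres.

Finding $\Lambda_k(n)$ is a long-standing problem. In all the solved cases the answer is $nk^{2/n}$. For $k=1$ this is due to Hersch \cite{Her} and El Soufi and Ilias \cite{EI86}. For $k=2$ it is due to Kim \cite{Kim}, following \cite{GNP}, \cite{Pet}. For $n=2$ and all $k$ it was proved by Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP}. As far as we know, no value with $n\ge3$ and $k\ge3$ has been determined.

The round metric has the eigenvalues $\omega_l=l(l+n-1)$, and $\omega_l$ first occurs at the index
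\[
k_l=\binom{n+l-1}{n}+\binom{n+l-2}{n}.
\]
It is a critical metric for the normalized eigenvalue with this index \cite{EI08}. We show that in high dimensions it is the global maximum.

\begin{theorem}\label{main}
For every $l\ge2$ there is $n_0(l)$ such that, for $n\ge n_0(l)$, every metric $g$ conformal to $g_0$ satisfies
\begin{equation}\label{eqmain}
\lambda_{k_l}(g)\Vol(g)^{2/n}\le l(l+n-1)\Vol(g_0)^{2/n}.
\end{equation}
Equality holds only if $g$ is a constant multiple of the pull-back of $g_0$ by a M\"obius transformation. In particular, $\Lambda_{k_l}(n)=\omega_l$.
\end{theorem}

For example, $l=2$ gives
\[
\Lambda_{n+2}(n)=2(n+1)
\]
for all large $n$, which is about twice the value for disjoint spheres. Some restriction on $n$ is necessary: by the lower bound of \cite{CE}, inequality (\ref{eqmain}) fails for $n=2$ and every $l\ge2$, and for $n=3$, $l=2$. We do not find the least $n_0(l)$, and the other indices $k\ge3$ remain open.

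Our second result concerns the operator $-\Delta-V$ on the round sphere, where $V$ is real and may change sign. Let $\mathcal N(V)$ be the number of its negative eigenvalues, and let $\mu$ be the round probability measure.

\begin{theorem}\label{pot}
Let $l\ge2$ and $n\ge10^6l^4$. If $V\in L^\infty(S^n)$ and $\mathcal N(V)\le k_l$, then
\[
\int V\,d\mu\le l(l+n-1),
\]
with equality only for constant $V$.
\end{theorem}

Lower bounds for $\mathcal N(V)$ in terms of $\int V$, with non-sharp constants, were obtained by Grigor'yan, Netrusov and Yau \cite{GNY} for $V\ge0$, and by Grigor'yan, Nadirashvili and Sire \cite{GNS} for signed $V$. The case $l=1$ of Theorem \ref{pot} holds in all dimensions \cite{EI92}. Karpukhin and Stern \cite{KS} and Vinokurov \cite{Vin} related maximizing densities in dimensions $n\ge3$ to harmonic maps, and \cite{Vin} gives singular maximizers on $S^n$ for $n\ge7$.

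Both proofs use that the multiplicity of $\omega_l$ is much larger than $k_l$. We sum the quadratic form over this eigenspace, in the manner of Kr\"oger \cite{Kro}, and show that the lower eigenspaces cannot make up for the resulting deficit. The difficulty is to exclude concentration of the metric or of the potential. For metrics we do this by repeatedly halving the index, with conformal cut-off functions as in \cite{Kor}, \cite{GNY}. For potentials we derive a conservation law for the variational problem of \cite{GNS}.

\section{A finite-dimensional reduction}

Unless stated otherwise, gradients refer to $g_0$, integrals are taken with respect to $\mu$, and $\|\cdot\|$ is the norm of $L^2(\mu)$. Let $\mathcal H_j$ be the space of spherical harmonics of degree $j$, let $d_j=\dim\mathcal H_j$, and let $\mathcal P_j=\mathcal H_0\oplus\dots\oplus\mathcal H_j$. We abbreviate
\[
k=k_l=\dim\mathcal P_{l-1},\qquad d=d_l,\qquad \omega=\omega_l .
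\]
For fixed $j$ we have $d_j\sim n^j/j!$ as $n\to\infty$. Moreover,
\begin{equation}\label{ratio}
\frac dk=\frac nl\cdot\frac{2l+n-1}{2l+n-2}>\frac nl,\qquad \omega-\omega_{l-1}\ge n .
\end{equation}

We recall some standard facts. If $\{Y_b\}$ is an orthonormal basis of $\mathcal H_j$, then $\sum_bY_b(x)Y_b(y)=d_jZ_j(x\cdot y)$, where $Z_j(t)$ is the mean of $(t+\sqrt{-1}\sqrt{1-t^2}\,\xi_1)^j$ over $\xi\in S^{n-1}$. Hence $\|Z_j(\,\cdot\cdot y)\|=d_j^{-1/2}$, and
\begin{equation}\label{zonal}
Z_1(t)=t,\qquad |Z_j(t)|\le t^2+1/n\quad(j\ge2).
\end{equation}
Also, for any Lipschitz $f$,
\begin{equation}\label{add}
\sum_bY_b^2=d_j,\qquad \sum_b|\nabla(fY_b)|^2=d_j\left(|\nabla f|^2+\omega_jf^2\right).
\end{equation}
We regard $f\in\mathcal H_j$ as a homogeneous harmonic polynomial on $\mathbb R^{n+1}$ and denote by $D^if$ the tensor of its Euclidean derivatives of order $i$. Its entries lie in $\mathcal H_{j-i}$. On the sphere $|Df|^2=|\nabla f|^2+j^2f^2$, so that
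\begin{equation}\label{der}
\|D^if\|^2=\kappa_j\cdots\kappa_{j-i+1}\|f\|^2,\qquad \kappa_j=j(2j+n-1).
\end{equation}
Finally, the hypercontractivity theorem of Mueller and Weissler \cite{MW} gives, for $f\in\mathcal H_j$, $j\le n$ and $p\ge2$,
\begin{equation}\label{hyp}
\|f\|_{L^p}\le(p-1)^{\omega_j/(2n)}\|f\|\le p^j\|f\|.
\end{equation}

The \emph{index} of a quadratic form $Q$ is the largest dimension of a subspace on which it is negative definite. The following remark will be used several times. If $Q$ has index at most $r$ and $A$ is a linear map from $\mathcal H_j$ to its domain, then $\sum_bQ(AY_b)$ does not depend on the orthonormal basis, and in a diagonalizing basis at most $r$ of its terms are negative.

Let $Q_0(u)=\int(|\nabla u|^2-\omega u^2)$. Choose an orthonormal basis $u_1,\dots,u_{k+d}$ of $\mathcal P_l$ consisting of spherical harmonics, the first $k$ of which span $\mathcal P_{l-1}$. For a quadratic form $Q$ on $W^{1,2}(S^n)$ set
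\[
\Theta=\sum_{a=1}^{k}\sum_{b=1}^{k+d}\big(Q(u_a,u_b)-Q_0(u_a,u_b)\big)^2,\qquad
\Gamma(v)=\sum_{a=1}^kQ(v,u_a)^2 .
\]

\begin{lemma}\label{schur}
If $Q$ has index at most $k$, then there is a quadratic form $\widetilde Q$ of index at most $4\Theta/n^2$ such that
\[
Q\le\widetilde Q\le Q+\frac2n\,\Gamma .
\]
Moreover, $\sum_b\Gamma(Y_b)\le\Theta$ for every orthonormal basis $\{Y_b\}$ of $\mathcal H_l$.
\end{lemma}

\begin{proof}
The restriction of $Q-Q_0$ to $\mathcal P_{l-1}$ has $r\le4\Theta/n^2$ eigenvalues greater than $n/2$. Let $E$ be the span of the other $k-r$ eigenvectors. By (\ref{ratio}), $Q(u)\le-\frac n2\|u\|^2$ on $E$. Let $\pi$ be the $Q$-orthogonal projection onto $E$ and put
\[
\widetilde Q(v)=Q(v-\pi v)=Q(v)+|Q(\pi v)|.
\]
If $\widetilde Q$ is negative definite on $F$, then $Q$ is negative definite on $E\oplus(1-\pi)F$, which has dimension $k-r+\dim F$. Thus $\dim F\le r$. Next,
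\[
Q(\pi v)^2=Q(v,\pi v)^2\le\Gamma(v)\|\pi v\|^2\le\frac2n\,\Gamma(v)\,|Q(\pi v)|,
\]
which gives the upper bound for $\widetilde Q$. The last claim holds because $Q_0(Y_b,u_a)=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

In this section $l$ is fixed and $n$ is large. The letter $K$ denotes a quantity of the form $(\log n)^C$, where $C$ depends only on $l$ and may change from line to line. The symbol $o(\cdot)$ refers to $n\to\infty$ and is uniform in the metric.

After scaling, $g=\rho^{2/n}g_0$ with $\int\rho=1$. Put $d\nu=\rho\,d\mu$, $\sigma=\rho^{1-2/n}$, and
\[
Q(u)=\int\sigma|\nabla u|^2-\omega\int u^2d\nu .
\]
We assume that $\lambda_k(g)\ge\omega$, that is, $Q$ has index at most $k$. We must show that $\rho\equiv1$ after $g$ is replaced by a suitable M\"obius image. The key step is an a priori estimate.

\begin{lemma}\label{crucial}
After a M\"obius transformation we have $\int x\,d\nu=0$ and
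\[
\int f^2d\nu\le K\|f\|^2\qquad\text{for all }f\in\mathcal P_{2l}.
\]
\end{lemma}

\subsection{Proof of Theorem \ref{main} assuming Lemma \ref{crucial}}

Set
\[
\zeta=\Big(1-\frac2n\Big)\rho+\frac2n-\sigma,\qquad \eta=\int\zeta=1-\int\sigma .
\]
The inequality of arithmetic and geometric means gives $\sigma\le(1-\frac4n)\rho+\frac4n\sqrt\rho$. Therefore
\begin{equation}\label{zeta}
\frac2n(\sqrt\rho-1)^2\le\zeta\le\rho+1,
\end{equation}
and it is enough to prove that $\eta=0$. By (\ref{add}), an orthonormal basis of $\mathcal H_l$ satisfies
\begin{equation}\label{deficit}
\sum_bQ(Y_b)=-d\omega\eta .
\end{equation}

For $f\in\mathcal P_{2l}$, the Cauchy--Schwarz inequality, (\ref{zeta}) and Lemma \ref{crucial} yield
\[
\Big(\int(\rho-1)f\Big)^2\le\int(\sqrt\rho-1)^2\int(\sqrt\rho+1)^2f^2\le Kn\eta\|f\|^2
\]
and
\[
\Big(\int\zeta f\Big)^2\le\eta\int(\rho+1)f^2\le K\eta\|f\|^2 .
\]
Let $\rho_m$ and $\sigma_m$ be the projections of $\rho-1$ and $\sigma-1$ onto $\mathcal H_m$. We have $\rho_0=\rho_1=0$ and $\sigma-1=(1-\frac2n)(\rho-1)-\zeta$. Hence
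\begin{equation}\label{comp}
\|\rho_m\|^2+\|\sigma_m\|^2\le K\eta\,n^{\lfloor m/2\rfloor},\qquad 0\le m\le2l .
\end{equation}

We now estimate $\Theta$. Let $u\in\mathcal H_i$, $v\in\mathcal H_j$ with $i\le l-1$, $j\le l$. Since $2\nabla u\cdot\nabla v=(\Delta+\omega_i+\omega_j)(uv)$, we have
\[
(Q-Q_0)(u,v)=\sum_m\int w_muv,\qquad w_m=\tfrac12(\omega_i+\omega_j-\omega_m)\sigma_m-\omega\rho_m,
\]
where $m\le i+j$ and $m\equiv i+j\pmod2$. Let $u,v$ run over orthonormal bases. By the addition formula and the Funk--Hecke formula,
\[
\sum_{u,v}\Big(\int w_muv\Big)^2=d_id_j\|w_m\|^2\int(Z_iZ_jZ_m)(x_1)\,d\mu(x).
\]
By H\"older's inequality and (\ref{hyp}) with $p=3$, the last integral is at most $K(d_id_jd_m)^{-1/2}$. So, by (\ref{comp}), the sum is at most
\[
K\eta\,n^{(i+j-m)/2+2+\lfloor m/2\rfloor}=K\eta\,n^{\lfloor(i+j)/2\rfloor+2}\le K\eta\,n^{l+1}.
\]
Consequently $\Theta\le K\eta\,n^{l+1}$.

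Take $\widetilde Q$ from Lemma \ref{schur}. By Lemma \ref{crucial}, $\widetilde Q(Y)\ge Q(Y)\ge-\omega K$ for every unit $Y\in\mathcal H_l$. Together with (\ref{deficit}) this gives
\[
-\frac{4\Theta}{n^2}\,\omega K\le\sum_b\widetilde Q(Y_b)\le-d\omega\eta+\frac{2\Theta}n .
\]
Thus $d\omega\eta\le K\Theta/n\le K\eta\,n^l$. Since $d\omega$ is of order $n^{l+1}$, we conclude that $\eta=0$ for large $n$. \qed

\subsection{Some auxiliary results}

Set
\[
L=\lceil\log n\rceil,\qquad \delta=n^{-3l},\qquad h=2L^6/\sqrt n .
\]
Distances are measured in $\mathbb R^{n+1}$. We call a probability measure $\tau$ on $S^n$ \emph{indecomposable} if $\int x\,d\tau=0$ and any two Borel sets of $\tau$-measure at least $\delta$ are at distance less than $h$. This is a concentration property in the sense of Gromov and Milman \cite{GM}. The next lemma follows a familiar pattern for passing from Lipschitz functions to polynomials (cf.\ \cite{AW}).

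\begin{lemma}\label{poin}
Let $\tau$ be indecomposable, let $f\in\mathcal H_j$ with $1\le j\le2l$, and let $M$ be a $\tau$-median of $f$. Then
\[
\int(f-M)^2d\tau\le K\sum_{i=1}^jn^{-i}\int|D^if|^2d\tau .
\]
\end{lemma}

\begin{proof}
Let $b_i^2=\int|D^if|^2d\tau$, and let $G\subset S^n$ be the set where $|D^if|^2\le8lb_i^2$ for all $1\le i\le j$. By Chebyshev's inequality $\tau(G)\ge3/4$. So each of the sets $G\cap\{f\ge M\}$ and $G\cap\{f\le M\}$ has measure at least $1/4$. Outside a set of measure $2\delta$, every point $x$ is within distance $h$ of both. Taylor's formula, centred at nearby points of these two sets, then gives
\[
|f(x)-M|\le\sqrt{8l}\,\sum_{i=1}^jh^ib_i .
\]
The exceptional set contributes at most $8\delta\sup f^2$ to the integral. By (\ref{add}) and (\ref{der}), and since $D^jf$ is constant,
\[
\delta\sup f^2\le\delta d_j\|f\|^2\le\|f\|^2\le n^{-j}b_j^2 . \qedhere
\]
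\end{proof}

\begin{lemma}\label{few}
Let $\tau$ be indecomposable and let $f_1,\dots,f_r\in\mathcal H_l$ be orthonormal in $L^2(\mu)$, where $r\le k$. Then
\[
\sum_{a=1}^r\int f_a^2\,d\tau\le\frac{Kd}n .
\]
\end{lemma}

\begin{proof}
The left side in Lemma \ref{poin} dominates the variance of $f$. In particular $\int(x\cdot y)^2d\tau(x)\le K/n$ for all $y\in S^n$. By (\ref{zonal}),
\begin{equation}\label{ZZ}
\iint Z_j(x\cdot y)\,d\tau(x)\,d\tau(y)\le K/n\qquad(j\ge1).
\end{equation}
Induction on the degree, applied to the entries of $D^if$, also gives
\begin{equation}\label{means}
\int f^2d\tau\le K\sum_{i=0}^ln^{-i}\Big|\int D^if\,d\tau\Big|^2,\qquad f\in\mathcal H_l .
\end{equation}
We sum (\ref{means}) over $f_1,\dots,f_r$. By (\ref{der}) and (\ref{ratio}), the terms with $i=l$ contribute at most $Kk\le Kd/n$. For $i<l$, complete the $f_a$ to an orthonormal basis of $\mathcal H_l$. The kernel $\sum_{a=1}^d\langle D^if_a(x),D^if_a(y)\rangle$ is rotation invariant and lies in $\mathcal H_{l-i}$ as a function of $x$. It therefore equals $cZ_{l-i}(x\cdot y)$, with $c=\sum_a\|D^if_a\|^2\le Kn^id$. By (\ref{ZZ}) these terms also contribute at most $Kd/n$.
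\end{proof}

\subsection{Proof of main Lemma \ref{crucial}}

In Steps 1--3 we show that $\nu$ is indecomposable after a M\"obius transformation. Step 4 deduces the estimate.

\emph{Step 1: an indecomposable piece.}
For an open set $U$, let $\ind U$ be the index of $Q$ on the Lipschitz functions vanishing outside $U$. If $U_1,U_2\subset U$ are disjoint, then $\ind U_1+\ind U_2\le\ind U$. We say that a Lipschitz function $\psi\ge0$ has \emph{depth} $q$ if
\begin{equation}\label{depth}
\int|\nabla\psi|^n\le q\,n^{n/2},\qquad \nu\{\psi\le qL^4\}\ge\delta^q,\qquad \ind\{\psi<L^6\}\le2^{-q}k .
\end{equation}
These conditions are preserved when $g$ and $\psi$ are moved by the same M\"obius transformation. The function $\psi=0$ has depth $0$.

Let $q_0=\lceil\log_2k\rceil+1=O(L)$. For large $n$ we have $\delta^{q_0}\ge e^{-L^3}$ and $(q_0+1)L^4<L^6$. Choose $\psi$ of the largest possible integer depth $q\le q_0$. By the pigeonhole principle there is an integer $t$ with $qL^4\le t<(q+1)L^4$ such that the sets
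\[
S=\{\psi\le t\},\qquad S'=\{\psi\le t+1\}
\]
satisfy $\nu(S')\le e^{1/L}\nu(S)$. Put $\gamma=\nu(S)\ge\delta^q$, so that $\nu(S'\setminus S)=o(\gamma)$ and $\gamma^{-2/n}=1+o(1)$. By concavity,
\begin{equation}\label{power}
s^{1-2/n}\le\gamma^{-2/n}\Big(s+\frac{2\gamma}n\Big)=s+o(\gamma)\qquad\text{for }0\le s\le\gamma .
\end{equation}
H\"older's inequality gives $\int_A\sigma\le\mu(A)^{2/n}\nu(A)^{1-2/n}$ for every Borel set $A$. Hence
\begin{equation}\label{holder}
\int_A\sigma\le\mu(A)^{2/n}\nu(A)+o(\gamma)\qquad\text{whenever }\nu(A)\le\gamma .
\end{equation}

Let $\chi=\min\{1,(t+1-\psi)_+\}$. Again by H\"older's inequality and (\ref{power}),
\begin{equation}\label{cut}
\int\sigma|\nabla\chi|^2\le\nu(S'\setminus S)^{1-2/n}\Big(\int|\nabla\psi|^n\Big)^{2/n}=o(n\gamma).
\end{equation}
Thus $Q(\chi)<0$. It follows that $2^{-q}k\ge1$, so $q<q_0$.

The probability measure $\tau=\gamma^{-1}\nu|_S$ has no atoms. By Hersch's lemma (\cite{Her}, \cite{LY}), a M\"obius transformation moves its centre of mass to the origin. We apply this transformation to $g$ and $\psi$, and claim that $\tau$ is now indecomposable.

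Otherwise there are $A_1,A_2\subset S$ at distance at least $h$ with $\nu(A_i)\ge\delta^{q+1}$. The functions
\[
\psi_i=\max\{\psi,\ \sqrt n\,\dist(\cdot,A_i)\}
\]
satisfy the first two conditions of (\ref{depth}) with $q+1$ in place of $q$. The sets $\{\psi_i<L^6\}$ are disjoint subsets of $\{\psi<L^6\}$, so one of them has index at most $2^{-q-1}k$. This contradicts the choice of $q$.

\emph{Step 2: H\"older's inequality is almost an equality on $S$.}
Let $j\in\{l-1,l\}$ and let $F\subset\mathcal H_j$ be a subspace with $\dim F\ge d_j/3$. For an orthonormal basis $\{f_a\}$ of $F$ set
\[
\alpha=\frac1{\dim F}\sum_af_a^2,\qquad \beta=\frac1{\omega_j\dim F}\sum_a|\nabla f_a|^2 .
\]
These are polynomials of degree at most $2l$ with mean $1$. By (\ref{add}) their values lie in $[0,3]$. From (\ref{holder}) we have $\int_S\sigma\le\gamma+o(\gamma)$ and $\int_{S'\setminus S}\sigma=o(\gamma)$. We expand $|\nabla(\chi f_a)|^2$ and bound the terms containing $\nabla\chi$ by (\ref{cut}) and the Cauchy--Schwarz inequality. This gives
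\begin{equation}\label{avg}
\frac1{\dim F}\sum_aQ(\chi f_a)=\omega_j\int_S\sigma\beta-\omega\int_S\alpha\,d\nu+o(n\gamma).
\end{equation}

Take first $F=\mathcal H_l$, for which $\alpha=\beta=1$. In a suitable basis at most $k$ of the numbers $Q(\chi f_a)$ are negative. Each is at least $-\omega\int_{S'}f_a^2d\nu$. By Lemma \ref{few} and (\ref{add}), their sum is at least
\[
-\omega\Big(\frac{\gamma Kd}{n}+d\,\nu(S'\setminus S)\Big)=-o(n\gamma d).
\]
So (\ref{avg}) implies
\begin{equation}\label{almost}
\int_S\sigma\ge\gamma-o(\gamma).
\end{equation}

\emph{Step 3: the piece is the whole sphere.}
Suppose that $q\ge1$. Then $\ind\{\psi<L^6\}\le k/2\le\frac23d_{l-1}$. So there is a subspace $F\subset\mathcal H_{l-1}$ with $\dim F\ge d_{l-1}/3$ such that $Q(\chi f)\ge0$ for all $f\in F$. Let $\varepsilon=1/(4l)$, and let $A$ be the set of points of $S$ where $|\alpha-1|>\varepsilon$ or $|\beta-1|>\varepsilon$.

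By Bernstein's inequality on great circles, $|\nabla\alpha|$ and $|\nabla\beta|$ are at most $6l$. L\'evy's inequality (see \cite{Led}) states that $\mu\{|\varphi-\int\varphi|>s\}\le2e^{-(n-1)s^2/2}$ when $|\nabla\varphi|\le1$. Hence $\mu(A)^{2/n}\le1-c$ for some $c=c(l)>0$. Applying (\ref{holder}) to $A$ and to $S\setminus A$, we get
\[
\int_S\sigma\le\gamma-c\,\nu(A)+o(\gamma).
\]
By (\ref{almost}), $\nu(A)=o(\gamma)$, and then $\int_A\sigma=o(\gamma)$ as well. Now (\ref{avg}) gives
\[
0\le(1+\varepsilon)\omega_{l-1}-(1-\varepsilon)\omega+o(n)=\big((2l-1)\varepsilon-1+o(1)\big)n,
\]
which is false for large $n$. Therefore $q=0$ and $\gamma=1$, so $\nu=\tau$ is indecomposable.

\emph{Step 4: conclusion.}
By (\ref{deficit}), the bound on the index of $Q$, and Lemma \ref{few}, we have $d\omega\eta\le\omega Kd/n$. That is, $\eta\le K/n$. If a set $A$ has $s=\nu(A)\ge1/2$, then
\[
1-\eta=\int\sigma\le(1-s)^{1-2/n}+s^{1-2/n}\mu(A)^{2/n}\le2^{2/n}-\tfrac12\big(1-\mu(A)^{2/n}\big).
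\]
So $\mu(A)^{2/n}\ge1-K/n$. Thus there is a number $p$ with $2\le p\le K$ such that $\mu(A)\ge e^{-p}$ for all such $A$.

Let $f\in\mathcal H_j$, $1\le j\le2l$, have $\nu$-median $M$. Taking $A=\{|f|\ge|M|\}$ and using (\ref{hyp}), we obtain
\[
|M|\le e\|f\|_{L^p}\le K\|f\|.
\]
By Lemma \ref{poin},
\[
\int f^2d\nu\le K\|f\|^2+K\sum_{i=1}^jn^{-i}\int|D^if|^2d\nu .
\]
Induction on $j$ and (\ref{der}) give $\int f^2d\nu\le K\|f\|^2$ on each $\mathcal H_j$ with $j\le2l$, and hence on $\mathcal P_{2l}$. \qed

\section{A variational problem}

From now on the metric is $g_0$. For $R>0$ consider the problem
\begin{equation}\label{optim}
\text{maximize }\ \overline V=\int V\quad\text{subject to }\ \mathcal N(V)\le k,\quad |V|\le R .
\end{equation}
It was studied in \cite{GNS}. We use from there that a maximizer exists \cite[Lemma 2.1]{GNS}. The non-negativity of maximizers is also due to \cite{GNS}. We recover it below, together with an analogue of the stress-energy identity for harmonic maps.

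\begin{lemma}\label{stress}
Let $V$ be a maximizer of \eqref{optim}. Then $V\ge0$. Moreover, there are a function $e$ and a symmetric $2$-tensor $T\ge0$ with $\tr T\le e$ and $\int e=\overline V$ such that, for all smooth $\varphi$,
\begin{equation}\label{cons}
\int e\,\Delta\varphi=2\int\langle T,\nabla^2\varphi\rangle,\qquad
\Big|\int(V-e)\varphi\Big|\le\frac{\overline V}{2R}\sup|\Delta\varphi| .
\end{equation}
\end{lemma}

\begin{proof}
Let $U$ be the kernel of $-\Delta-V$. No $V'$ with $|V'|\le R$ can satisfy both $\int(V'-V)>0$ and $\int(V'-V)u^2<0$ for all $u\in U\setminus\{0\}$. Indeed, by first-order perturbation theory \cite{Kato}, the zero eigenvalues would become positive for the potential $V+t(V'-V)$ with small $t>0$. This potential would be admissible and would have a larger integral.

We separate the corresponding convex sets in $\mathbb R\times\mathrm{Sym}^2U^*$. This gives $a\ge0$ and $\theta=\sum_i\phi_i^2$ with $\phi_i\in U$, not both zero, such that
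\[
\int(V'-V)(a-\theta)\le0\qquad\text{whenever }|V'|\le R .
\]
Since $\int V\theta=\sum\int|\nabla\phi_i|^2\ge0$, the choice $V'=-R$ excludes $a=0$. So we may take $a=1$. Then $V=R$ a.e.\ on $\{\theta<1\}$ and $V=-R$ a.e.\ on $\{\theta>1\}$.

The $\phi_i$ belong to $W^{2,p}$ for all $p<\infty$. Put $T=\sum d\phi_i\otimes d\phi_i$, so that
\[
\tfrac12\Delta\theta=\tr T-V\theta .
\]
Testing this equation with $(\theta-1)_+$ shows that $\theta\le1$. On $\{\theta=1\}$ we have $d\theta=0$ and $\Delta\theta=0$ a.e., so $V=\tr T$ there. It follows that $V\ge0$, $V(1-\theta)=R(1-\theta)$ and $V\,d\theta=R\,d\theta$. Set
\[
e=\tr T+R(1-\theta)=V+\tfrac12\Delta\theta .
\]
Then $\int e=\overline V$ and $2\operatorname{div}T=d\tr T-V\,d\theta=de$, which is the first claim in (\ref{cons}). The second follows from $\int(V-e)\varphi=\frac12\int(1-\theta)\Delta\varphi$ and $R\int(1-\theta)\le\overline V$.
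\end{proof}

\begin{lemma}\label{apriori}
Let $n\ge10^6l^4$, let $R$ be large enough in terms of $n$ and $l$, and set $B=23ln$. Then every maximizer $V$ of \eqref{optim} satisfies
\[
\int Vf^2\le B\|f\|^2\qquad\text{for all }f\in\mathcal P_{3l}.
\]
\end{lemma}

\begin{proof}
For $R\ge\omega$ the constant $\omega$ is admissible, so $\overline V\ge\omega$. Define $a_j\ge0$ by letting $\overline Va_j^2$ be the maximum of $\int ef^2$ over unit $f\in\mathcal H_j$. Thus $a_0=1$, and we put $a_{-1}=0$. For $f\in\mathcal H_j$ and $\varphi=f^2/2$ we have
\[
\Delta\varphi=|Df|^2-\kappa_jf^2,\qquad \nabla^2\varphi\ge-\big(|f|\,|D^2f|+jf^2\big)g_0,
\]
because $\nabla^2f$ is the tangential part of $D^2f$ minus $jfg_0$. By (\ref{cons}),
\[
(\kappa_j-2j)\int ef^2\le\int e|Df|^2+2\int e|f|\,|D^2f| .
\]
Since $2j\le\kappa_j/4$, it follows from (\ref{der}) that $\frac34a_j^2\le a_{j-1}^2+2a_ja_{j-2}$ for $j\ge1$. By induction, $a_j\le2^j$. For large $R$, the second part of (\ref{cons}) then gives
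\begin{equation}\label{crude}
\int VY^2\le2\cdot4^{8l}\,\overline V\,\|Y\|^2,\qquad Y\in\mathcal H_{8l}.
\end{equation}

Let the unit vector $f\in\mathcal P_{3l}$ maximize $b=\int Vf^2$. Then $b\ge\overline V$, and $f^2\le\dim\mathcal P_{3l}\le(n+2)^{3l}$. The form $Y\mapsto\int(|\nabla(fY)|^2-Vf^2Y^2)$ on $\mathcal H_{8l}$ has at most $k\le(n+2)^{l-1}$ negative eigenvalues. Computing its trace by (\ref{add}) and using (\ref{crude}), we find
\[
d_{8l}\,(b-\omega_{3l}-\omega_{8l})\le2\cdot4^{8l}(n+2)^{4l-1}\,b\le\tfrac12\big(16(n+2)\big)^{4l}\,b .
\]
Square-free monomials are harmonic, so $d_{8l}\ge(n/8l)^{8l}\ge(16(n+2))^{4l}$. Hence $b\le2(\omega_{3l}+\omega_{8l})\le B$.
\end{proof}

\section{Proof of Theorem \ref{pot}}

It suffices to show that, for all large $R$, the only maximizer of (\ref{optim}) is the constant $\omega$. Let $V$ be a maximizer, so that $V\ge0$ and $\overline V\ge\omega$. Let $Q(u)=\int(|\nabla u|^2-Vu^2)$. By Lemma \ref{apriori} and the inequality $\omega_{3l}\le B$,
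\begin{equation}\label{bounded}
|Q(u,v)|\le B\|u\|\,\|v\|,\qquad u,v\in\mathcal P_{3l}.
\end{equation}

Put $W=V-\omega$, let $w$ be its orthogonal projection onto $\mathcal P_{2l}$, and let $s=\|w\|^2$. On $\mathcal P_l$ we have $(Q-Q_0)(u,v)=-\int wuv$. By Bessel's inequality and (\ref{add}),
\[
\Theta\le\sum_{a=1}^k\|wu_a\|^2=ks .
\]
Take $\widetilde Q$ from Lemma \ref{schur}. Set $\varepsilon=n/(5B^2)$ and $f=1+\varepsilon w$, and consider the sum $\Sigma=\sum_b\widetilde Q(fY_b)$ over an orthonormal basis of $\mathcal H_l$.

We first bound $\Sigma$ from above. Since $\int W\ge0$, $W\ge-\omega$ and $\omega_{2l}+\omega\le B$, formula (\ref{add}) gives
\[
\sum_bQ(fY_b)=d\int\big(|\nabla f|^2-Wf^2\big)\le d\,(-2\varepsilon+B\varepsilon^2)\,s .
\]
By Lemma \ref{schur} and (\ref{bounded}),
\[
\sum_b\Gamma(fY_b)\le2\Theta+2\varepsilon^2B^2\sum_b\|wY_b\|^2\le2\,(k+\varepsilon^2B^2d)\,s .
\]
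Therefore
\[
\Sigma\le\Big(\frac{4k}n-2\varepsilon d+\Big(B+\frac{4B^2}n\Big)\varepsilon^2d\Big)s .
\]

On the other hand, in a suitable basis at most $4ks/n^2$ terms of $\Sigma$ are negative, and by Lemma \ref{apriori}
\[
\widetilde Q(fY_b)\ge-\int Vf^2Y_b^2\ge-2B-2\varepsilon^2\int Vw^2Y_b^2 .
\]
Since $\sum_b\int Vw^2Y_b^2=d\int Vw^2\le Bds$, we obtain
\[
\Sigma\ge-\Big(\frac{8Bk}{n^2}+2B\varepsilon^2d\Big)s .
\]
Suppose that $s>0$. We have $3B+4B^2/n\le1/\varepsilon$ and $4/n\le B/n^2$. So the two bounds for $\Sigma$ yield $\varepsilon d\le9Bk/n^2$, that is,
\[
\frac dk\le45\,(23l)^3<10^6l^3 .
\]
This contradicts (\ref{ratio}). Hence $s=0$.

It follows that $\Theta=0$ and $\widetilde Q\ge0$, and that $Q(Y)=\Gamma(Y)=0$ for all $Y\in\mathcal H_l$. For any $v\in W^{1,2}(S^n)$ and $t\in\mathbb R$, Lemma \ref{schur} now gives
\[
0\le\widetilde Q(Y+tv)\le2tQ(Y,v)+O(t^2).
\]
Thus $\int WYv=-Q(Y,v)=0$. So $WY=0$ for all $Y\in\mathcal H_l$, and $W=0$ by (\ref{add}). \qed

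\end{document}
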